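\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=30mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\hgt}{ht}

\title{Finite simple quotients of the tame fundamental group\\ in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}\quad
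With finitely many exceptions of each Lie type, every finite simple group of Lie type in characteristic $p$ is shown to be the Galois group of a cover of the projective line in characteristic $p$ which is tamely ramified over three points and unramified elsewhere. The covers are pulled back from the Lang map. We write them down explicitly when $p$ is fixed, and we deform the construction to reach all large $p$.

\section{Introduction}

Let $k$ be an algebraic closure of $\F_p$ and let
$$\Pi_p=\pi_1^{\mathrm{t}}(\PP^1_k\setminus\{0,1,\infty\})$$
be the tame fundamental group. We call a finite group a \emph{tame three-point group in characteristic $p$} if it is a quotient of $\Pi_p$. By Grothendieck \cite{SGA1}, such a group is generated by two elements, and this condition is sufficient for groups of order prime to $p$. It is an open problem to decide which other groups occur. Bell, Booher, Chen and Liu pose this question in \cite[\S1.1]{BBCL} and note that they know of no conjectural answer. We study it for the simple groups of Lie type in characteristic $p$.

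We first fix some notation. Let $\Phi$ be an irreducible root system, $\cG$ the simply connected Chevalley group scheme of type $\Phi$ over $\Z$, and $G=\cG_k$. Let $F\colon G\to G$ be the standard $p$-th power Frobenius, and let $\tau$ be one of the endomorphisms in Table~\ref{tab:types}. It commutes with $F$. For $m\geq 1$ we set
$$Q=p^m,\qquad \sigma=\tau F^m .$$
When $Q$ is large, the fixed point group $G^\sigma$ is quasisimple. All but finitely many finite simple groups of Lie type are of the form $G^\sigma/Z(G^\sigma)$.

\begin{table}[h]
\centering
\caption{The endomorphisms $\tau$}\label{tab:types}
\begin{tabular}{|l|l|l|}
\hline
$\tau$ & Type of $G^\sigma$ & $p$\\
\hline
identity & untwisted & any\\
graph automorphism & ${}^2A_r$, ${}^2D_r$, ${}^3D_4$, ${}^2E_6$ & any\\
special isogeny, $\tau^2=F$ & ${}^2B_2$, ${}^2F_4$ & $2$\\
special isogeny, $\tau^2=F$ & ${}^2G_2$ & $3$\\
\hline
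\end{tabular}
\end{table}

If wild ramification is allowed, these groups are well understood. Nori \cite{Nori} realized $G(\F_q)$ over the affine line by pulling back the Lang map. Explicit equations were found in \cite{AM}, and the existence of such covers is a case of Abhyankar's conjecture, proved by Raynaud \cite{Ray94}. However, every nontrivial connected \'etale cover of the affine line is wild at infinity.

Much less is known about tame covers. The good reduction criterion of Raynaud \cite{Ray99} and Obus \cite{Obus} requires a cyclic Sylow $p$-subgroup. Up to small exceptions, the only simple groups of Lie type in characteristic $p$ with this property are the groups $\mathrm{PSL}_2(p)$, whose three-point covers were analysed by Bouw and Wewers \cite{BW}. In \cite{BBCL}, moduli of elliptic curves are used to realize infinitely many alternating and symmetric groups for each $p\geq5$. On projective curves, the Frobenius periodic bundles of Ducrohet and Mehta \cite{DM} give \'etale covers with group contained in $\GL_n(p^f)$, but the exponent $f$ is not controlled. We know of no earlier result that gives tame three-point covers for a family of higher rank groups in the defining characteristic.

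Like Nori, we consider the equation $\sigma(\xi)=A\xi$, where $A$ is a $G$-valued function on the curve. In \S\ref{s:prelim} we find conditions on $A$ under which the resulting cover is tame and connected. We then meet these conditions in two ways.

\begin{enumerate}[(i)]
\item For fixed $p$ and large $m$, we attach a Borel subgroup to each of the three branch points. We take for $A$ a product of cocharacters of their pairwise intersections, evaluated at sparse $p$-th powers of units. Sparse products of Frobenius twists were used for differential Galois groups by Matzat and van der Put \cite{MP}.

\item For large $p$, we start with the function $A$ from (i) in one auxiliary characteristic and deform it to a family over $\Z[1/2]$. Tameness becomes a Frobenius fixed point equation on the parameter space. We solve it with Hrushovski's theorem, which is also the tool used in \cite{DM}.
\end{enumerate}

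These constructions are carried out in \S\ref{s:tori} and \S\ref{s:deform}. Together they give our main result.

\begin{thm}\label{t:main}
For every irreducible root system $\Phi$ there is a constant $Q_0$ with the following property. For every prime $p$, every $\tau$ as in Table~\ref{tab:types} and every $Q=p^m\geq Q_0$, the group $G^\sigma$ is a tame three-point group in characteristic $p$. If $\tau$ is the identity, the ramification indices can be taken to divide $Q-1$.
\end{thm}

The first construction also applies in higher genus.

\begin{thm}\label{t:curves}
Let $U$ be obtained by removing at least three points from a smooth connected projective curve over an algebraically closed field of characteristic $p$. For given $\Phi$ and $\tau$, the group $G^\sigma$ is a quotient of $\pi_1^{\mathrm t}(U)$ for all sufficiently large $m$.
\end{thm}

Dividing by the center in Theorem~\ref{t:main} gives the following answer to the question of \cite{BBCL}, for groups of bounded rank in their defining characteristic.

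\begin{cor}\label{c:simple}
Among the finite simple groups of Lie type of rank at most $r$, all but finitely many are tame three-point groups in their defining characteristic. In particular, this holds for all but finitely many simple groups of exceptional Lie type, including the Suzuki and Ree groups.
\end{cor}

Tame covers lift to the Witt vectors \cite[XIII]{SGA1}, and three-point covers in characteristic zero descend to $\overline{\mathbb Q}$. Hence:

\begin{cor}
For $Q\geq Q_0$ there is a $G^\sigma$-Galois cover of $\PP^1_{\overline{\mathbb Q}}$, unramified outside $\{0,1,\infty\}$, with good reduction at a place above $p$.
\end{cor}

The Fermat curve of degree $q-1$ is an abelian cover of $\PP^1$ with ramification index $q-1$ over $0$, $1$ and $\infty$. Since $G(\F_q)$ is perfect for large $q$, Abhyankar's lemma gives:

\begin{cor}
For every sufficiently large prime power $q$, the curve $x^{q-1}+y^{q-1}=z^{q-1}$ over $\overline{\F}_q$ has a connected \'etale Galois cover with group $G(\F_q)$.
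\end{cor}

We do not compute $Q_0$. Our results leave open the classical groups of large rank over a fixed field, and they do not address groups of Lie type in characteristic different from $p$.

\section{Preliminary results}\label{s:prelim}

Let $\cB$ be the standard Borel subgroup of $\cG$. Write $B=\cB_k$, and let $T\subset B$ be the standard maximal torus. Both are stable under $F$ and $\tau$. The positive roots are those of $B$, and $x_\alpha$ denotes the root homomorphism of $\alpha\in\Phi$. A rational cocharacter $\lambda$ of $T$ is \emph{antidominant} if $\langle\alpha,\lambda\rangle\leq0$ for all $\alpha>0$. We put $\|\lambda\|=\max_{\alpha\in\Phi}|\langle\alpha,\lambda\rangle|$. The Lie algebra of $G$ is $\fg$.

Throughout this section, $U$ is the complement of three points $P_1,P_2,P_3$ in a smooth connected projective curve over $k$. We fix $u_0\in U(k)$ and put $K=k(U)$. The Lang map $\xi\mapsto\sigma(\xi)\xi^{-1}$ is a finite \'etale $G^\sigma$-torsor over $G$, with $G^\sigma$ acting on the right \cite{St}. Therefore each $A\in G(\cO(U))$ defines a finite \'etale $G^\sigma$-torsor
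$$Y_A=\{(u,\xi)\in U\times G:\ \sigma(\xi)=A(u)\xi\}\longrightarrow U .$$

We need two known theorems. The first is due to Larsen and Pink \cite[Theorem 0.5]{LP}.

\begin{thm}\label{t:lp}
The adjoint Chevalley group scheme of type $\Phi$ has a representation $V_\Phi$ over $\Z$ with the following property, for every $p$. Let $\Delta\subset G^{\ad}(k)$ be a finite subgroup such that every $\Delta$-invariant subspace of $V_\Phi\otimes k$ is $G^{\ad}$-invariant. Then there is a Steinberg endomorphism $\sigma'$ of $G^{\ad}$ such that the derived group of $(G^{\ad})^{\sigma'}$ is simple and
$$\big((G^{\ad})^{\sigma'}\big)^{\mathrm{der}}\subset\Delta\subset (G^{\ad})^{\sigma'}.$$
\end{thm}

We view $V_\Phi$ as a representation of $\cG$. After adding the adjoint representation to it, we may assume that it is nontrivial in every characteristic.

The second is a special case of Hrushovski's twisted Lang--Weil estimate \cite[Theorem 1.1]{Hr}. It follows from the main theorem of Shuddhodan and Varshavsky \cite{SV}, applied to the correspondence $\{(\varphi(w),w)\}$, whose degree is bounded independently of $p$.

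\begin{thm}\label{t:hr}
Let $\cX$ be a quasi-projective scheme over $\Z$, let $\cW\subset\cX$ be open, and let $\varphi\colon\cW\to\cX$ be a morphism. There is a constant $M$ such that, whenever $\cX_k$ is irreducible, $\varphi\colon\cW_k\to\cX_k$ is dominant and $p^m\geq M$, some $w\in\cW(k)$ satisfies $w=F^m(\varphi(w))$.
\end{thm}

We next study the local situation at a branch point. Let $O=k[[t]]$ and let $I$ be the Iwahori subgroup $\{g\in G(O): g(0)\in B\}$. For an antidominant cocharacter $\lambda$ of $T$, put
$$C_\lambda=\lambda(t)I\subset G(k((t))).$$
This coset is independent of the uniformizer $t$.

\begin{lem}\label{l:coset}
Let $\lambda$ and $\nu$ be antidominant cocharacters of $T$.
\begin{enumerate}[(i)]
\item If $b\in B(O)$, then $bC_\lambda=C_\lambda=C_\lambda b$.
\item If $f\in O$ has valuation $e$, then $\nu(f)C_\lambda=C_{\lambda+e\nu}$.
\item If $g\in G(O)$ and $g\equiv1\pmod{t^e}$ with $e>\|\lambda\|$, then $gC_\lambda=C_\lambda$.
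\end{enumerate}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{e:conj}
\lambda(t)^{-1}x_\alpha(c)\lambda(t)=x_\alpha(t^{-\langle\alpha,\lambda\rangle}c).
\end{equation}
Hence $\lambda(t)^{-1}B(O)\lambda(t)\subset B(O)\subset I$, which gives (i). Part (ii) follows from $T(O)\subset I$. In (iii), the element $g$ lies in the big cell and its root coordinates are divisible by $t^e$. By \eqref{e:conj}, those of $\lambda(t)^{-1}g\lambda(t)$ are divisible by $t$, so this element lies in $I$.
\end{proof}

\begin{lem}\label{l:tame}
Let $\lambda$ be antidominant, with $\|\lambda\|<Q$. Suppose that $A\in gC_\lambda h^{-1}$, where $g,h\in G(k)$ and $gB=\sigma(h)B$. Then $\sigma(\xi)=A\xi$ has a solution in $G(k((t^{1/N})))$ for some $N$ prime to $p$. If $\tau$ is the identity, one can take $N=Q-1$.
\end{lem}

\begin{proof}
The endomorphism $\sigma$ acts on cocharacters by $\sigma_*=Q\tau_*$. There is a permutation $\alpha\mapsto\alpha'$ of $\Phi$, preserving positivity, such that $\alpha'\circ\tau$ is $\alpha$ or $p\alpha$. Thus $\tau_*^{-1}$ preserves antidominance and does not increase $\|\cdot\|$. It follows that
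$$\mu=(\sigma_*-1)^{-1}\lambda=\sum_{j\geq1}\sigma_*^{-j}\lambda$$
is antidominant and that $\|\mu\|\leq\|\lambda\|/(Q-1)\leq1$. Since $\det(\sigma_*-1)\equiv\pm1\pmod p$, the cocharacter $N\mu$ is integral for some $N$ prime to $p$. If $\tau$ is the identity, then $N=Q-1$ will do. Put $\mu(t)=(N\mu)(t^{1/N})$.

By Lemma~\ref{l:coset}(i) we can write $A=\sigma(h)\lambda(t)yh^{-1}$ with $y\in I$. The substitution $\xi=h\mu(t)\eta$, together with $\sigma_*\mu=\lambda+\mu$, turns our equation into
$$\sigma(\eta)=\big(\mu(t)^{-1}y\mu(t)\big)\eta .$$
Now $y$ is a product of an element of $T(O)$, of elements $x_\alpha(c)$ with $\alpha>0$ and $c\in O$, and of elements $x_\alpha(c)$ with $\alpha<0$ and $c\in tO$. Formula \eqref{e:conj} for $\mu$ shows that $\mu(t)^{-1}y\mu(t)\in G(k[[t^{1/N}]])$. The ring $k[[t^{1/N}]]$ is strictly henselian and the Lang map is finite \'etale and surjective, so a solution $\eta$ exists.
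\end{proof}

Let $V$ be a finite-dimensional representation of $G$. We say that $A\in G(\cO(U))$ is \emph{$V$-dense} if $A(u_0)=1$ and every subspace of $V$ which is invariant under all the values $A(u)$, $u\in U(k)$, is $G$-invariant. Both of our constructions use the following criterion.

\begin{prop}\label{p:crit}
Let $\lambda_1,\lambda_2,\lambda_3$ be antidominant cocharacters. There is a constant $M$, depending only on $\Phi$ and the $\lambda_i$, with the following property. Assume that $Q\geq M$ and that $A\in G(\cO(U))$ satisfies:
\begin{enumerate}[(a)]
\item $A$ is $V_\Phi$-dense.
\item For $i=1,2,3$, the expansion of $A$ at $P_i$ lies in $g_iC_{\lambda_i}h_i^{-1}$, where $g_i,h_i\in G(k)$ and $g_iB=\sigma(h_i)B$.
\end{enumerate}
Then $Y_A\to U$ is connected and tamely ramified. If $\tau$ is the identity, its ramification indices divide $Q-1$.
\end{prop}

We prove connectedness by means of heights. For a finite extension $L/K$ and a point $z=(z_0:\dots:z_n)\in\PP^n(L)$, let
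$$\hgt(z)=-\frac1{[L:K]}\sum_v\min_j v(z_j),$$
where $v$ runs over the places of $L$, normalized to have value group $\Z$. This number is unchanged if $L$ is enlarged. Fix embeddings of $\cG$ and of its adjoint group in general linear groups over $\Z$. The height of a matrix is that of the point whose coordinates are $1$ and the matrix entries. The height of a subspace is that of its Pl\"ucker point. The following facts are immediate from the definition.

\begin{enumerate}[(H1)]
\item Constant matrices have height $0$. Moreover $\hgt(gg')\leq\hgt(g)+\hgt(g')$ and $\hgt(F(g))=p\hgt(g)$. A polynomial map of degree $d$ multiplies the height of a matrix by at most $d$. In particular, for a representation $V$ over $k$ or over $\Z$ there is a constant $c_V$ such that $\hgt(gW)\leq c_V\hgt(g)$ for every constant subspace $W$ of $V$.
\item The height of a $K$-rational point is a nonnegative integer, and it is zero only for constant points. If the point is rational over the subfield $K^{p^a}$ of $p^a$-th powers, its height is divisible by $p^a$.
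\end{enumerate}

\begin{lem}\label{l:height}
There is a constant $c$, depending only on $\Phi$, such that if $Q\geq c$ and $\xi\in G(L)$ satisfies $\sigma(\xi)=A\xi$, then $\hgt(\xi)\leq c\hgt(A)/Q$.
\end{lem}

\begin{proof}
Either $\tau$ is an automorphism defined over $\Z$, or $p\leq3$ and $\tau^2=F$. In both cases (H1) gives $\hgt(\xi)\leq c_1\hgt(\tau(\xi))$, with $c_1$ depending only on $\Phi$. Hence
$$\frac{Q}{c_1}\hgt(\xi)\leq Q\hgt(\tau(\xi))=\hgt(\sigma(\xi))\leq\hgt(A)+\hgt(\xi),$$
and we can take $c=2c_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:crit}]
The assertions about ramification follow from Lemma~\ref{l:tame} as soon as $Q>\max_i\|\lambda_i\|$. In the rest of the proof $Q$ is large, and the constants implied by $\ll$ and $\gg$ depend only on $\Phi$ and the $\lambda_i$.

Let $Y$ be a component of $Y_A$, let $\Gamma\subset G^\sigma$ be its stabilizer, and let $L=k(Y)$. The extension $L/K$ is Galois with group $\Gamma$, which acts on the tautological solution $\xi\in G(L)$ by right multiplication. We must show that $\Gamma=G^\sigma$. By (b), the entries of $A$ have poles of bounded order at the three points $P_i$, and they have no other poles. So $\hgt(A)\ll1$, and Lemma~\ref{l:height} gives
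\begin{equation}\label{e:small}
\hgt(\xi)\ll1/Q .
\end{equation}

We first check the hypothesis of Theorem~\ref{t:lp}. Let $W\subset V_\Phi\otimes k$ be $\Gamma$-invariant. Then $\xi W$ is a $K$-rational point of a Grassmannian. Its height is less than $1$ by \eqref{e:small}, so it is a constant subspace $W_1$. Now consider
$$AW_1=\sigma(\xi)W .$$
The left side is $K$-rational and has height $\ll1$. The right side is rational over $L^Q$, because $\sigma(\xi)=F^m(\tau(\xi))$ and $k$ is perfect. Since $L/K$ is separable, $L^Q\cap K=K^Q$. By (H2) the height of $AW_1$ is divisible by $Q$, so it is zero. Thus $A(u)W_1=A(u_0)W_1=W_1$ for all $u$. By (a), $W_1$ is $G$-invariant, and hence so is $W=\xi^{-1}W_1$.

Let $\bar\Gamma$ and $\bar\xi$ be the images of $\Gamma$ and $\xi$ in $G^{\ad}$. Theorem~\ref{t:lp} provides a Steinberg endomorphism $\sigma'$ with
$$\big((G^{\ad})^{\sigma'}\big)^{\mathrm{der}}\subset\bar\Gamma\subset(G^{\ad})^{\sigma'}.$$
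By \cite{St}, $\sigma'$ is the composite of an inner automorphism and $\tau'F^{m'}$, where $\tau'$ is as in Table~\ref{tab:types} and $m'\geq0$. The element $\beta=\sigma'(\bar\xi)\bar\xi^{-1}$ is fixed by $\Gamma$, so it lies in $G^{\ad}(K)$.

Suppose that $\beta$ is constant. Then $\bar\xi$ maps the connected curve $Y$ into a fiber of the Lang map of $\sigma'$, which is finite. It follows that $\xi$ is constant, and hence that $A=1$. This contradicts (a). Therefore, by (H1), (H2) and \eqref{e:small},
$$1\leq\hgt(\beta)\ll p^{m'}\hgt(\xi)\ll p^{m'}/Q .$$
The order formulas for finite groups of Lie type now give
$$|\Gamma|\geq\big|\big((G^{\ad})^{\sigma'}\big)^{\mathrm{der}}\big|\gg p^{m'\dim G}\gg Q^{\dim G}\gg|G^\sigma| .$$
So the index $n$ of $\Gamma$ in $G^\sigma$ is bounded. If $n>1$, the action of the quasisimple group $G^\sigma$ on the cosets of $\Gamma$ has central kernel, and so $|G^\sigma/Z(G^\sigma)|\leq n!$. This is impossible for large $Q$.
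\end{proof}

\section{The three tori method}\label{s:tori}

In this section $p$ is fixed, and $U$, $P_1,P_2,P_3$, $u_0$ are as in \S\ref{s:prelim}. We identify a point $gB$ of $G/B$ with the Borel subgroup $gBg^{-1}$. By Lemma~\ref{l:coset}(i), the set $gC_\lambda h^{-1}$ depends only on $gB$ and $hB$.

\begin{lem}\label{l:omega}
There is a dense open subset $\Omega\subset(G/B)^3$, defined over $\F_p$, such that for $(B_1,B_2,B_3)\in\Omega$ the $B_i$ are pairwise opposite and the three maximal tori $B_i\cap B_j$ generate $G$.
\end{lem}

\begin{proof}
Let $B^-$ be the Borel subgroup opposite to $B$ that contains $T$. A triple in which $B_2$ and $B_3$ are opposite to $B_1$ is conjugate to $(B,B^-,vB^-v^{-1})$. Here $v$ lies in the unipotent radical of $B$ and is unique up to conjugation by $T$. Write $v=\prod_{\alpha>0}x_\alpha(c_\alpha)$ in a fixed order. The condition that all $c_\alpha$ be nonzero defines a dense open set of triples, and this set is defined over $\F_p$.

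Assume this condition, and let $H$ be generated by $B_1\cap B_2=T$ and $B_1\cap B_3=vTv^{-1}$. Then $H$ is a closed connected subgroup of $B$. Its unipotent radical $H_u$ is normalized by $T$, so it is the product, in our order, of the root groups that it contains \cite[14.4]{Bo}. The two tori are conjugate under $H_u$, and no nontrivial unipotent element of $B$ normalizes $T$. Hence $v\in H_u$. It follows that $H_u$ contains every positive root group, so $H=B_1$.

Let $\Omega$ be the set of triples which satisfy this condition and also the one with $B_1$ and $B_2$ interchanged. For such a triple the tori generate a group containing the opposite Borel subgroups $B_1$ and $B_2$, and this group is $G$.
\end{proof}

\begin{prop}\label{p:tori}
Let $V$ be a finite-dimensional representation of $G$. There are antidominant cocharacters $\lambda_1,\lambda_2,\lambda_3$ such that, for every $(g_1B,g_2B,g_3B)\in\Omega(k)$, some $A\in G(\cO(U))$ has the following properties:
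\begin{enumerate}[(i)]
\item For $i=1,2,3$, the expansion of $A$ at $P_i$ lies in $g_iC_{\lambda_i}g_i^{-1}$.
\item $A$ is $V$-dense.
\end{enumerate}
\end{prop}

\begin{proof}
The group of divisor classes of degree zero on a curve over $k$ is torsion, and so is $k^\times$. Hence, for $\{i,j,l\}=\{1,2,3\}$ with $i<j$, there is a function $f_{ij}$ whose divisor is a positive multiple of $P_i-P_j$ and which satisfies
$$f_{ij}(P_l)=f_{ij}(u_0)=1 .$$
Fix a finite set $\Lambda$ of antidominant cocharacters whose images generate $T$. Number the triples $(i,j,\nu)$, with $i<j$ and $\nu\in\Lambda$, from $1$ to $n$.

Put $B_i=g_iBg_i^{-1}$, and choose $g_{ij}\in G(k)$ conjugating $(B,B^-)$ to $(B_i,B_j)$. Let $q_1<q_2<\dots<q_n$ be powers of $p$, to be chosen below. If $(i,j,\nu)$ is the $a$-th triple, define
$$A_a=g_{ij}\,\nu(f_{ij}^{\,q_a})\,g_{ij}^{-1}.$$
Finally, let
$$A=A_nA_{n-1}\cdots A_1 .$$
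Then $A\in G(\cO(U))$ and $A(u_0)=1$. We show that (i) and (ii) hold if each $q_a$ is large enough in terms of $q_1,\dots,q_{a-1}$. The required bounds will not depend on the point of $\Omega$.

For (i), we prove by induction on $a$ that at each point $P_s$ we have
$$A_a\cdots A_1\in g_sC_{\lambda_{s,a}}g_s^{-1},$$
where $\lambda_{s,a}$ is antidominant and independent of the point of $\Omega$. For $a=0$ we take $\lambda_{s,0}=0$. Suppose that the claim holds for $a-1$, and let $(i,j,\nu)$ be the $a$-th triple. Let $e(P_i-P_j)$ be the divisor of $f_{ij}$, and let $P_l$ be the third point.

At $P_i$, we have $g_{ij}B=g_iB$. By Lemma~\ref{l:coset}(i) and (ii), the claim holds with $\lambda_{i,a}=\lambda_{i,a-1}+eq_a\nu$.

At $P_j$, let $\dot w$ represent the longest element $w_0$ of the Weyl group. Then $g_{ij}\dot wB=g_jB$, the cocharacter $\nu^*=-w_0\nu$ is antidominant, and
$$A_a=(g_{ij}\dot w)\,\nu^*(f_{ij}^{-q_a})\,(g_{ij}\dot w)^{-1}.$$
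So the claim holds with $\lambda_{j,a}=\lambda_{j,a-1}+eq_a\nu^*$.

At $P_l$, we have $f_{ij}\equiv1\pmod t$. As $q_a$ is a power of $p$, it follows that $A_a\equiv1\pmod{t^{q_a}}$. If $q_a>\|\lambda_{l,a-1}\|$, Lemma~\ref{l:coset}(iii) gives the claim with $\lambda_{l,a}=\lambda_{l,a-1}$. This proves (i), with $\lambda_s=\lambda_{s,n}$.

For (ii), note that by (H1) there is a constant $c$, depending only on $V$, $\Lambda$ and the $f_{ij}$, such that $\hgt(A_aW)\leq cq_a$ for all $a$ and all subspaces $W\subset V$. We require that $q_{a+1}>cq_a$.

Let $W$ be invariant under all values of $A$. We show by induction on $a$ that $A_aW=W$. If this is known for the indices below $a$, then
$$A_aW=(A_n\cdots A_{a+1})^{-1}W .$$
For $a=n$ this is the assertion. For $a<n$, the right side is rational over $K^{q_{a+1}}$, while the left side has height less than $q_{a+1}$. By (H2), $A_aW$ is constant, and evaluation at $u_0$ shows that it equals $W$.

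Each $f_{ij}$ takes infinitely many values. Hence $W$ is invariant under $g_{ij}\nu(\mathbb G_m)g_{ij}^{-1}$ for all $i<j$ and $\nu\in\Lambda$, and therefore under the three tori $B_i\cap B_j$. By Lemma~\ref{l:omega}, $W$ is $G$-invariant.
\end{proof}

\begin{cor}\label{c:fixed}
For all sufficiently large $m$, the curve $U$ has a connected tame $G^\sigma$-cover. If $\tau$ is the identity, the ramification indices can be taken to divide $Q-1$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{p:tori} with $V=V_\Phi\otimes k$. The cocharacters $\lambda_i$ do not depend on $m$. The map induced by $\tau$ on $(G/B)^3$ is dominant and defined over $\F_p$. So Theorem~\ref{t:hr}, applied to its restriction to $\Omega$, shows that for large $m$ there is a point of $\Omega$ with $g_iB=\sigma(g_i)B$ for all $i$. The corresponding function $A$ satisfies the hypotheses of Proposition~\ref{p:crit} with $h_i=g_i$.
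\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curves}]
Filling in punctures induces a surjection of tame fundamental groups, so we may assume that there are exactly three. The pointed curve has a smooth specialization to a pointed curve over $k$, and the specialization map of tame fundamental groups is surjective \cite[XIII]{SGA1}. The theorem now follows from Corollary~\ref{c:fixed}.
\end{proof}

\begin{rmk}
The exponents $q_a$ must be distinct powers of $p$ that are smaller than $Q$. This method therefore requires $m$ to be large, and it gives nothing for the groups $G(\F_p)$. These are treated in the next section.
\end{rmk}

\section{The deformation method}\label{s:deform}

From now on $U=\PP^1\setminus\{0,1,\infty\}$, which we regard as a scheme over $\Z[1/2]$. We take $(P_1,P_2,P_3)=(0,1,\infty)$ and $u_0=-1$. The functions $t_1=t$, $t_2=t-1$ and $t_3=1/t$ are units on $U$ and local parameters at the three points. Put $U_i=U\cup\{P_i\}$ and $\cX=(\cG/\cB)^3$.

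Choose an odd prime $p_0$ such that the adjoint representation is irreducible in characteristic $p_0$. Any sufficiently large prime has this property. Apply Proposition~\ref{p:tori} in characteristic $p_0$ with $V=\fg$, and let $\lambda_1,\lambda_2,\lambda_3$ be the resulting cocharacters. They are defined over $\Z$, and they remain fixed in this section.

\begin{prop}\label{p:deform}
There are an open subscheme $\cW\subset\cX$ and a morphism $\varphi\colon\cW\to\cX$ such that the following assertions hold for all but finitely many primes $p$:
\begin{enumerate}[(i)]
\item $\cW_k$ is nonempty and $\varphi\colon\cW_k\to\cX_k$ is dominant.
\item Let $w=(g_iB)_i\in\cW(k)$ and $\varphi(w)=(h_iB)_i$. Then there is a function $A_w\in G(\cO(U_k))$ whose expansion at $P_i$ lies in $g_iC_{\lambda_i}h_i^{-1}$ for $i=1,2,3$, and which is $V$-dense for every representation $V$.
\end{enumerate}
\end{prop}

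\begin{proof}
Let $\cX_0\subset\cX_{\Z[1/2]}$ be the product of the three big cells. It is an affine space over $\Z[1/2]$, and the tautological flags over it have representatives $g_1,g_2,g_3\in\cG(\cX_0)$. Recall that we have fixed an embedding $\cG\subset\GL_d$. Define a vector bundle $\mathcal E$ on $\PP^1\times\cX_0$ by requiring that it be $\cO^d$ on $U\times\cX_0$, and that the columns of $g_i\lambda_i(t_i)$ be a basis on $U_i\times\cX_0$.

Let $\cW_1\subset\cX_0$ be the set of points over which $\mathcal E$ is a trivial bundle on $\PP^1$. Since $H^1(\PP^1,\cO)=0$, this set is open. Over $\cW_1$, the direct image of $\mathcal E$ is locally free and commutes with base change, and evaluation at $u_0$ identifies it with $\cO^d$. Thus there is a unique matrix $A\in\GL_d(U\times\cW_1)$ such that $A(u_0)=1$ and
\begin{equation}\label{e:factor}
A=g_i\lambda_i(t_i)\kappa_i,\qquad \kappa_i\in\GL_d(U_i\times\cW_1),\qquad i=1,2,3 .
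\end{equation}
The uniqueness also holds on each geometric fiber.

On such a fiber the cosets $G\kappa_i$ agree over $U$, so they define a morphism from $\PP^1$ to $G\backslash\GL_d$. This variety is affine because $G$ is reductive \cite{Ri}. The morphism is therefore constant, and its value at $u_0$ is the trivial coset. As $\cW_1$ is reduced, $A$ and the $\kappa_i$ take values in $\cG$. Define
$$h_i=\kappa_i(P_i)^{-1},\qquad \varphi=(h_1\cB,h_2\cB,h_3\cB)\colon\cW_1\to\cX .$$
For a geometric point $w$, let $A_w$ be the corresponding specialization of $A$. Since $\kappa_ih_i$ equals $1$ at $P_i$, equation \eqref{e:factor} shows that the expansion of $A_w$ at $P_i$ lies in $g_iC_{\lambda_i}h_i^{-1}$.

Let $\cW\subset\cW_1$ be the set of points $w$ which satisfy the following two conditions.
\begin{enumerate}[(a)]
\item $\varphi$ is quasi-finite at $w$.
\item Over an algebraic closure of the residue field of $w$, no nonzero proper subspace of $\fg$ is invariant under all values of $A_w$.
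\end{enumerate}
Condition (a) is open. To see that (b) is open, expand $\mathrm{Ad}(A)$ in a basis of the free $\Z[1/2]$-module $\cO(U)$. A subspace is invariant under all values of $A_w$ if and only if it is invariant under the finitely many matrix coefficients of this expansion, evaluated at $w$. Such subspaces form a closed subset of a Grassmannian bundle over $\cW_1$, and its image in $\cW_1$ is closed.

We claim that $\cW$ is nonempty. Work in characteristic $p_0$, and let $w=(g_iB)_i$ be a point of $\Omega\cap\cX_0$. Let $A'$ be the function given by Proposition~\ref{p:tori}. Then $A'(u_0)=1$, and at $P_i$ we have
$$\lambda_i(t_i)^{-1}g_i^{-1}A'\in Ig_i^{-1}.$$
So $A'$ has a factorization of the form \eqref{e:factor}. Hence $w\in\cW_1$ and $A_w=A'$. Moreover $\kappa_i(P_i)\in Bg_i^{-1}$, which means that $\varphi(w)=w$. Thus $\varphi$ is the identity on a dense open subset of the fiber in characteristic $p_0$, and (a) holds there. Condition (b) also holds there, because $A'$ is $\fg$-dense and $\fg$ is irreducible. This proves the claim.

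A nonempty open subscheme of an affine space over $\Z[1/2]$ has nonempty fibers in all but finitely many characteristics. In any such characteristic $\cW_k$ and $\cX_k$ are irreducible of the same dimension, so (a) gives (i).

It remains to prove the density assertion in (ii). Let $H\subset G$ be the closed subgroup generated by the values of $A_w$. It is connected, since $U$ is irreducible and $A_w(u_0)=1$. By (b) it acts irreducibly on $\fg$, and in particular it is nontrivial. Its Lie algebra is then a nonzero $H$-invariant subspace of $\fg$, so it is all of $\fg$. Hence $H=G$, and $A_w$ is $V$-dense for every $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $p>3$, the endomorphism $\tau$ is one of finitely many automorphisms of $\cG$ that are defined over $\Z$ and preserve $\cB$. Apply Theorem~\ref{t:hr} to $\tau\circ\varphi\colon\cW\to\cX$. We find a constant $p_1$, depending only on $\Phi$, such that for every prime $p\geq p_1$ and every $m\geq1$ there is a point $w=(g_iB)_i\in\cW(k)$ with
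$$w=F^m(\tau(\varphi(w))),\qquad\text{that is,}\qquad g_iB=\sigma(h_i)B\quad(i=1,2,3).$$
By Proposition~\ref{p:deform}(ii), the function $A_w$ satisfies conditions (a) and (b) of Proposition~\ref{p:crit}. The cocharacters $\lambda_i$ are independent of $p$ and $m$, so after increasing $p_1$ we may assume that $Q$ exceeds the constant of that proposition. Then $Y_{A_w}$ is a connected tame $G^\sigma$-cover of $U_k$, with ramification indices dividing $Q-1$ if $\tau$ is the identity.

For each of the finitely many primes $p<p_1$, including those for which $\tau$ can be a special isogeny, Corollary~\ref{c:fixed} gives the same conclusion for all but finitely many $m$. Only finitely many triples $(p,\tau,m)$ remain, and we choose $Q_0$ larger than all the corresponding values of $p^m$.
\end{proof}

\end{document}
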